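\documentclass[12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\def\bbC{\mathbb C}\def\bbR{\mathbb R}\def\bbZ{\mathbb Z}
\def\cH{\mathcal H}\def\cA{\mathcal A}\def\cT{\mathcal T}
\def\scS{\mathscr S}\def\scF{\mathscr F}\def\sL{\mathsf L}\def\cc{\mathsf c}
\def\re{\mathrm e}\def\ri{\mathrm i}\def\vac{\mathbf 1}
\def\ze{\zeta}\def\uh{\underline h}\def\uL{\underline L}
\def\ba{\pmb a}\def\bb{\pmb b}\def\bz{\pmb\zeta}\def\bo{\pmb\omega}
\def\<{\langle}\def\>{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Rea}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Every simple unitary full vertex operator algebra\\ satisfies the Osterwalder-Schrader axioms}
\author{Claude}
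\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Adamo, Moriwaki and Tanimoto derived the conformal Osterwalder-Schrader axioms for a simple unitary full vertex operator algebra (full VOA) from three further assumptions: local $C_1$-cofiniteness, polynomial energy bounds and polynomial spectral density. We remove all three. The main step is that every unitary full VOA satisfies polynomial energy bounds, with the optimal exponent for pointlike fields. We deduce that all $n$-point functions exist and satisfy the axioms, including both forms of the linear growth condition.

As an application, every simple unitary VOA is strongly local, as conjectured by Carpi, Kawahigashi, Longo and Weiner.
\end{abstract}

\section{Introduction}

A two-dimensional conformal field theory can be described algebraically, by a graded space of fields with an associative operator product expansion. In the chiral case this leads to vertex operator algebras (VOAs), and in the non-chiral case to full field algebras \cite{HK} and full VOAs \cite{Mor}. General quantum field theory is instead axiomatized through Wightman fields, nets of von Neumann algebras, or Euclidean correlation functions \cite{OS73,OS75}. The axioms of a full VOA involve only four-point functions and contain no quantitative estimate. The Osterwalder-Schrader (OS) axioms involve all $n$-point functions, with control of their growth in $n$. One would like to know whether unitarity is enough to pass from the former to the latter. For four-point functions this passage is studied in \cite{KQR}.

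Adamo, Moriwaki and Tanimoto \cite[Theorem 3.1]{AMT} proved a conformal version of the OS axioms for simple unitary full VOAs under three additional hypotheses. Local $C_1$-cofiniteness provides the $n$-point functions. Polynomial energy bounds and polynomial spectral density provide the linear growth condition. Each hypothesis has to be checked separately in examples.

Energy bounds have been an open problem even for VOAs. Carpi, Kawahigashi, Longo and Weiner conjectured that every simple unitary VOA is strongly local, that is, it is energy-bounded and its smeared fields generate a local net \cite[Conjecture 8.18]{CKLW}. A weaker form of energy bounds was obtained for all unitary VOAs in \cite{RTT}, and the bounds were extended to new classes in \cite{CT}. The conjecture was recently proved for strongly rational VOAs \cite{OAI}. Henriques and Tener showed that strong locality is equivalent to coming from a conformal net and to several other regularity conditions \cite{HT25,HT26a,HT26b}, and left open whether these always hold.

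In this work we show that no additional hypothesis is needed. Let $H=L_0+\bar L_0$. For every unitary full VOA $F$ we find a constant $C$ such that
\[
 |\<u',Y(a,1)u\>|\le C\,\|E^Ha\|\,\|u'\|\,\|u\|
\]
for all $a\in F$ and all $u,u'$ of energy at most $E$, where $E\ge2$ (Theorem \ref{th:energy}). A field of dimension $\Delta$ thus grows at most like $E^\Delta$, and this exponent is optimal. From this estimate we construct the $n$-point functions (Theorem \ref{th:corr}). We then prove the conformal OS axioms for every simple unitary full VOA (Theorem \ref{th:OS}). We also obtain the condition (E0$''$) of \cite{OS75}, which was left open in \cite[Section 5]{AMT}. In the chiral case the optimal exponent implies the conjecture of \cite{CKLW} (Theorem \ref{th:local}).

The estimate comes from the four-point function of two states of energy at most $E$. In one channel it is a squared norm, and $H-\Rea(L_2+\bar L_2)$ is bounded below there. This forces the other channel, at scale $1/E$, to be dominated by fields whose dimension is bounded in terms of the central charge alone. These fields span a finite-dimensional space, and their contribution is at most a constant times the square root of the whole. Hence the whole is bounded.

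Several ingredients have precedents. The lower bound is a simple case of the quantum energy inequalities of Fewster and Hollands \cite{FH}. That Virasoro symmetry and positivity force the exchange of low weights is familiar in the bootstrap literature, cf.\ \cite{MSZ,CGMP}. Adve \cite{Adve} derived $L^4$ and $L^\infty$ bounds from crossing equations and discreteness in the setting of hyperbolic surfaces. Our passage from global to local energy bounds in the chiral case adapts the method of Carpi, Tanimoto and Weiner \cite{CTW}.

The paper is organized as follows. Section \ref{sec:pre} recalls full VOAs and the OS axioms. Section \ref{sec:energy} proves the energy bounds, and Section \ref{sec:corr} constructs the correlation functions. The OS axioms are verified in Section \ref{sec:OS}. Section \ref{sec:chiral} treats the chiral case, and Section \ref{sec:outlook} lists what remains open.

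\section{Preliminaries}\label{sec:pre}

\subsection{Notations}
Scalar products are antilinear in the first entry. We write $X_n(\bbC)$ for the set of $n$-tuples $\bz$ of distinct complex numbers. For $\uh=(h,\bar h)$ with $h-\bar h\in\bbZ$ and $\ze\ne0$, the monomial $z^h\bar z^{\bar h}$ is evaluated as
\[
 \ze^{\uh}:=|\ze|^{h+\bar h}(\ze/|\ze|)^{h-\bar h}.
\]
This is multiplicative in $\ze$ and commutes with complex conjugation. Constants $C$ may change from line to line.

\subsection{Full vertex operator algebras and unitarity}
We use the definitions of \cite[Section 2.2]{AMT} and list what we need from them. A \textbf{full VOA} is a space $F=\bigoplus F_{h,\bar h}$, where $h,\bar h\ge0$ and $h-\bar h\in\bbZ$. It has a vacuum $\vac$, conformal vectors $\nu,\bar\nu$, and vertex operators $Y(a,z,\bar z)=\sum a(r,s)z^{-r-1}\bar z^{-s-1}$. For homogeneous $a$ we write $\uh_a=(h_a,\bar h_a)$ for its weights and $\Delta_a=h_a+\bar h_a$. The spaces $F_{\le E}=\bigoplus_{h+\bar h\le E}F_{h,\bar h}$ are finite-dimensional.

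The mode $a(r,s)$ shifts weights by $(h_a-r-1,\bar h_a-s-1)$. So for $\ze\neq0$ we have a linear map $Y(a,\ze)$ from $F$ to $\overline F=\prod F_{h,\bar h}$. If $\omega^{\uL}$ acts as $\omega^{\uh}$ on $F_{h,\bar h}$, then
\begin{equation}\label{eq:scale}
 \omega^{\uL}\,Y(a,\ze)\,\omega^{-\uL}=Y(\omega^{\uL}a,\omega\ze).
\end{equation}
The following properties are axioms or are contained in \cite[Proposition 2.1]{AMT}.
\begin{itemize}
\item[(F1)] The modes $L_n,\bar L_n$ of $\nu,\bar\nu$ form commuting Virasoro algebras with central charges $c,\bar c$. The grading is given by $L_0,\bar L_0$, and $L_{-1}\vac=0$. For $n\ge-1$,
\[
 [L_n,Y(a,\ze)]=\sum_{j\ge0}\binom{n+1}{j}\ze^{n+1-j}Y(L_{j-1}a,\ze),\qquad \partial_\ze Y(a,\ze)=Y(L_{-1}a,\ze).
\]
The same holds with $\bar L_n$ and $\bar\ze$.
\item[(F2)] $Y(\vac,\ze)=\mathrm{id}$ and $Y(a,\ze)b=\re^{\ze L_{-1}+\bar\ze\bar L_{-1}}Y(b,-\ze)a$.
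\item[(F3)] Let $a,b,v\in F$ and $u\in\bigoplus F_{h,\bar h}^*$. There is a real analytic function $\mu$ on $\{\ze_1\ne\ze_2,\ \ze_1\ze_2\ne0\}$ such that
\[
 u(Y(a,\ze_1)Y(b,\ze_2)v),\quad u(Y(b,\ze_2)Y(a,\ze_1)v),\quad u(Y(Y(a,\ze_1-\ze_2)b,\ze_2)v),
\]
summed over the intermediate homogeneous components, converge absolutely to $\mu$ for $|\ze_1|>|\ze_2|$, $|\ze_2|>|\ze_1|$ and $|\ze_2|>|\ze_1-\ze_2|$, respectively.
\end{itemize}

A full VOA is \textbf{unitary} if it has an invariant bilinear form $(\cdot,\cdot)$ and an antilinear involutive automorphism $\phi$ such that $\<u,v\>=(\phi u,v)$ is positive definite, with $\|\vac\|=1$. The bilinear form is symmetric, as in \cite[Proposition 5.3.6]{FHL}. Hence $J=(-1)^{\uL}\phi$ is an antiunitary involution. Invariance reads
\begin{equation}\label{eq:adj}
 \<u,Y(a,\ze)v\>=\big\<Y\big(\re^{\bar\ze L_1+\ze\bar L_1}\,\bar\ze^{-2\uL}Ja,\,1/\bar\ze\big)u,\,v\big\>.
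\end{equation}
In particular $L_n^*=L_{-n}$, $\bar L_n^*=\bar L_{-n}$ and $c,\bar c\ge0$. A homogeneous vector $a$ is \textbf{quasi-primary} if $L_1a=\bar L_1a=0$, and \textbf{Hermite} if $Ja=a$. For quasi-primary $a$, invariance of the bilinear form becomes
\begin{equation}\label{eq:bil}
 (u,Y(a,\ze)v)=(-\ze^{-2})^{\uh_a}\,(Y(a,1/\ze)u,v).
\end{equation}
A unitary $F$ is simple if and only if $F_{0,0}=\bbC\vac$ \cite[Proposition 2.6]{AMT}.

Let $\cH\subset\overline F$ be the Hilbert completion of $F$, let $H=L_0+\bar L_0$, and let $\Pi_E$ be the projection onto $F_{\le E}$. By \eqref{eq:adj}, $\|Y(a,\ze)b\|^2$ is a series of the first type in (F3), taken at $(1/\bar\ze,\ze)$. Hence
\begin{equation}\label{eq:inH}
 Y(a,\ze)b\in\cH\qquad\text{for } a,b\in F,\ 0<|\ze|<1 .
\end{equation}

\subsection{OS axioms on $\bbR^2$}
We follow \cite[Section 2.5]{AMT} and write $\ze=\tau+\ri\xi$. Let $\Upsilon$ be a finite set of Hermite quasi-primary vectors. For $\ba\in\Upsilon^n$ put $\uh_j=\uh_{a_j}$ and $\Delta_j=\Delta_{a_j}$, and let $\ba^{\mathrm{op}}$ be the reversed tuple. The Schwartz norms are
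\[
 |f|_p=\sup_{\bz,\,|\alpha|\le p}(1+|\bz|^2)^{p/2}|\partial^\alpha f(\bz)|.
\]
Let $\scS_{\ne}(\bbR^{2n})$ consist of the Schwartz functions that vanish with all derivatives outside $X_n(\bbC)$. Let $\scS_+(\bbR^{2n})$ consist of those that do so outside $\{0<\tau_1<\dots<\tau_n\}$. Put $\theta\ze=-\bar\ze$ and $\Theta f^*(\bz)=\overline{f(\theta\ze_n,\dots,\theta\ze_1)}$. For $\gamma\in\mathrm{PSL}_2(\bbC)$ set\footnote{The factor $|(\gamma^{-1})'|^2$ is the real Jacobian. It is printed without the square in \cite{AMT}, which makes no difference for Euclidean motions.}
\[
 f_\gamma(\bz)=\prod_j|(\gamma^{-1})'(\ze_j)|^2\,(\gamma^{-1})'(\ze_j)^{-\uh_j}\cdot f(\gamma^{-1}\bz).
\]
The \textbf{conformal OS axioms} for linear functionals $S_n^{\ba}$ on $\scS_{\ne}(\bbR^{2n})$, with $S_0=1$, are the following.
\begin{itemize}
\item[(OS0$'$)] (Linear growth) There are $s,C_1,C_2$ with $|S_n^{\ba}(f)|\le C_1(n!)^{C_2}|f|_{sn}$ for all $n,\ba,f$.
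\item[(OS1)] (Euclidean invariance) $S_n^{\ba}(f_\gamma)=S_n^{\ba}(f)$ for all translations and rotations $\gamma$.
\item[(OS2)] (Reflection positivity) $\sum_{\ba,\bb}S^{(\bb^{\mathrm{op}},\ba)}(\Theta(f^{\bb})^*\otimes f^{\ba})\ge0$ for each finite family $f^{\ba}\in\scS_+$, indexed by tuples of arbitrary lengths.
\item[(OS3)] (Symmetry) $S_n^{\ba}$ is invariant under simultaneous permutations of labels and variables.
\item[(OS4)] (Clustering) For $f,g\in\scS_+$, and $g_w$ the translate of $g$ by $w\in\ri\bbR$,
\[
 \lim_{|w|\to\infty}S_{m+n}^{(\ba^{\mathrm{op}},\bb)}(\Theta f^*\otimes g_w)=S_m^{\ba^{\mathrm{op}}}(\Theta f^*)\,S_n^{\bb}(g).
\]
\item[(OSC)] (Conformal invariance) $S_n^{\ba}(f_\gamma)=S_n^{\ba}(f)$ if $f$ has compact support and $\gamma$ sends no point of the support to $\infty$.
\end{itemize}
The stronger form of linear growth in \cite{OS75} is
\begin{itemize}
\item[(E0$''$)] Each $S_n^{\ba}$ extends to a tempered distribution on $\bbR^{2n}$, and there are $s,C_1,C_2$ with $|S_n^{\ba}(f_1\otimes\dots\otimes f_n)|\le C_1(n!)^{C_2}\prod_j|f_j|_s$ for all $n,\ba$ and $f_j\in\scS(\bbR^2)$.
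\end{itemize}

\section{Polynomial energy bounds}\label{sec:energy}

\begin{theorem}\label{th:energy}
Let $F$ be a unitary full VOA. There is a constant $C$ such that, for all $E\ge2$, $a\in F$ and $u,u'\in F_{\le E}$,
\[
 |\<u',Y(a,1)u\>|\le C\,\|E^Ha\|\,\|u'\|\,\|u\|.
\]
\end{theorem}

The proof occupies Sections \ref{sec:vir}--\ref{sec:close}. It only uses points on the real axis, so we work with the diagonal Virasoro algebra $\sL_n=L_n+\bar L_n$, of central charge $\cc=c+\bar c$. Put
\[
 P=\sL_{-1},\qquad K=\sL_1,\qquad B=P-K .
\]
Note that $JK=-KJ$ and $\re^{\alpha K}\lambda^H=\lambda^H\re^{\alpha\lambda K}$ for $\lambda>0$.

\subsection{Estimates for the Virasoro algebra}\label{sec:vir}

\begin{lemma}\label{lm:vir}
\begin{enumerate}
\item For $A\in\{L_1,\bar L_1,K\}$ and $E\ge0$ we have $\|A\Pi_E\|\le E$ and $\|A^*\Pi_E\|\le E+1$.
\item For $\psi\in D(H)$ we have $\sL_2\psi\in\cH$ and $\Rea\<\psi,(H-\sL_2)\psi\>\ge-(1+\cc/8)\|\psi\|^2$.
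\item If $E\ge1$ and $|\lambda_n|\le1$, then $\|\Pi_E\sum_{n\in\bbZ}\lambda_n\sL_n\Pi_E\|\le CE^2$, where $C$ depends only on $\cc$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use a standard descent, cf.\ \cite[Proposition 3.3]{CTW}. Let $A$ be a finite linear combination of the $L_n,\bar L_n$ with $n\ge k\ge1$. Then $A\Pi_E=0$ for $E<k$. For $E\geq k$ we have $\|A\Pi_E\|\le\|\Pi_{E-k}A\|=\|A^*\Pi_{E-k}\|$. Since $\|A^*v\|^2=\|Av\|^2+\<v,[A,A^*]v\>$,
\begin{equation}\label{eq:descent}
 \|A\Pi_E\|^2\le\|A\Pi_{E-k}\|^2+\|\Pi_{E-k}[A,A^*]\Pi_{E-k}\|.
\end{equation}

(1) Here $0\le[A,A^*]\le2H$. The first bound follows by induction from $(E-1)^2+2(E-1)\le E^2$, and the second by taking adjoints.

(2) Here $[\sL_2,\sL_{-2}]=4H+\cc/2$, and $(E-2+\cc/8)^2+4(E-2)+\cc/2\le(E+\cc/8)^2$. So $\|\sL_2\Pi_E\|\le E+\cc/8$ by induction. If $\psi_\Delta$ are the components of $\psi$ in the eigenspaces of $H$, then
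\[
 |\<\psi,\sL_2\psi\>|\le\tfrac12\sum_\Delta(\Delta+\cc/8)\big(\|\psi_{\Delta-2}\|^2+\|\psi_\Delta\|^2\big)\le\<\psi,(H+1+\cc/8)\psi\>.
\]

(3) Fix $E$, and let $t$ be the supremum of the norm over all $(\lambda_n)$. It is finite, because only $|n|\le E$ contribute. Let $A=\sum_{k\le n<2k}\lambda_n\sL_n$. In $[A,A^*]$ each $\sL_j$ has a coefficient of modulus at most $4k^2$, and the central term is at most $\cc k^4$. Iterating \eqref{eq:descent} at most $E/k$ times gives $\|A\Pi_E\|^2\le4Ekt+\cc Ek^3$. Sum the square roots over the powers of two $k\le E$, and treat negative $n$ by taking adjoints. This gives $t\le E+14E\sqrt t+4\sqrt{\cc}\,E^2$, hence $t\le CE^2$.
\end{proof}

\subsection{A doubling inequality}

For $p\in(-1,1)$ let
\[
 R_p=(1-p^2)^H\re^{-pK},\qquad m_p(z)=\frac{z+p}{1+pz}.
\]
The operator $R_p$ is invertible on each $F_{\le E}$. For $-1<q<p<1$ and $u,v\in F$ define
\[
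 \Psi(p,q;u,v)=\re^{qP}\,Y(R_pu,p-q)\,R_qv\in\overline F.
\]
This is the state with $u$ and $v$ inserted at $p$ and $q$, in the local coordinates $m_p$ and $m_q$. Each of its components is a finite sum, real analytic in $(p,q)$.

For a real power series $g=\sum_{n\ge-1}g_nz^{n+1}$, let $\sL(g)=\sum g_n\sL_n$, acting on $F$, and let $m_p^*g=(g\circ m_p)/m_p'$. For $n\geq-1$ the Virasoro relations give
\[
 \re^{-qP}\sL_n\re^{qP}=\sL\big((z+q)^{n+1}\big),\qquad R_p^{-1}\sL_nR_p=(1-p^2)^n\,\sL\big(z^{n+1}(1+pz)^{1-n}\big).
\]
The second identity says that $\sL(g(p+\cdot))R_p=R_p\sL(m_p^*g)$ for polynomials $g$. With (F1) we obtain, for every real polynomial $g$,
\begin{equation}\label{eq:ward}
 \sL(g)\Psi(p,q;u,v)=\Psi(p,q;\sL(m_p^*g)u,v)+\Psi(p,q;u,\sL(m_q^*g)v).
\end{equation}
Moreover,
\[
 (1-p^2)R_p^{-1}PR_p=P+2pH+p^2K,\qquad (1-p^2)R_p^{-1}\partial_pR_p=-2pH-(1+p^2)K .
\]
The sum of these is $B$. By (F1), therefore,
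\begin{equation}\label{eq:move}
 (1-p^2)\partial_p\Psi=\Psi(p,q;Bu,v),\qquad(1-q^2)\partial_q\Psi=\Psi(p,q;u,Bv).
\end{equation}

\begin{lemma}\label{lm:boost}
For $t>0$ let $\Psi_t(u,v)=\Psi(\tanh t,-\tanh t;u,v)$. Then $\Psi_t(u,v)\in D(H)$, it is a smooth $\cH$-valued function of $t$, and
\[
 \|\Psi_t(u,v)\|=\|Y(R_xu,x)v\|,\qquad x=\tanh 2t.
\]
\end{lemma}
\begin{proof}
Let $\psi(s)=\Psi(\tanh(2t+s),\tanh s;u,v)$. Then $\psi(0)=Y(R_xu,x)v$, which lies in $\cH$ by \eqref{eq:inH}. We have $B=\sL(1-z^2)$ and $m_p^*(1-z^2)=1-z^2$. So \eqref{eq:ward} and \eqref{eq:move} give $\psi'(s)=B\psi(s)$ componentwise.

By Lemma \ref{lm:vir}(1), every $w\in F$ is an analytic vector for the skew-symmetric operator $B$. Thus the closure of $B$ generates a unitary group. The functions $\<w,\psi(s)\>$ and $\<w,\re^{sB}\psi(0)\>$ are real analytic on $\bbR$, and both have $k$-th derivative $\<(-B)^kw,\psi(0)\>$ at $0$. Hence $\psi(s)=\re^{sB}\psi(0)$. Taking $s=-t$ gives the equality of norms.

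Let $\Gamma(a,b)=\re^{-P}Y(a,2)b$ and $p=\tanh t$. By \eqref{eq:scale},
\[
 \Psi_t(u,v)=p^H\,\Gamma(p^{-H}R_pu,\ p^{-H}R_{-p}v).
\]
Since $R_{\pm p}$ are invertible, $p^H\Gamma(a,b)\in\cH$ for all $a,b\in F$ and all $0<p<1$. Such a function of $p$ is smooth and takes values in $D(H)$. The two arguments of $\Gamma$ vary smoothly in a finite-dimensional space, and the lemma follows.
\end{proof}

From now on fix $E\ge2$. For $0<\delta<1$ put $x=\sqrt{1-\delta^2}$ and
\[
 M(\delta)=\sup\big\{\|Y(R_xu,x)v\| : u,v\in F_{\le E},\ \|u\|=\|v\|=1\big\}.
\]

\begin{lemma}\label{lm:doubling}
There is $\Lambda>0$, depending only on $\cc$, such that
\[
 M(\delta)\le(2\delta/\delta')^\Lambda M(\delta')\qquad\text{for }0<\delta'\le\delta\le1/E.
\]
\end{lemma}
\begin{proof}
Write $\delta=1/\cosh2t$ and $p=\tanh t$. Then $x=\tanh2t$ and $p^2=(1-\delta)/(1+\delta)$. So $\delta\le1/E$ implies $p\ge\frac12$ and $1-p^2\le2/E$.

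We apply \eqref{eq:ward} to $g=z-z^3$, for which $\sL(g)=H-\sL_2$. Here
\[
 m_p^*g=m_p(z)(1-z^2)=p(1-z^2)+(1-p^2)(z-pz^2)-(1-p^2)^2\frac{z^3}{1+pz}.
\]
Thus $\sL(m_p^*g)=pB+Z_p$, where
\[
 Z_p=(1-p^2)(H-pK)-(1-p^2)^2\sum_{n\ge2}(-p)^{n-2}\sL_n .
\]
The operators $Z_{\pm p}$ preserve $F_{\le E}$. By Lemma \ref{lm:vir}(1) and (3), their norms on this space are bounded by a constant depending only on $\cc$.

By \eqref{eq:move}, $\partial_t\Psi_t(u,v)=\Psi_t(Bu,v)-\Psi_t(u,Bv)$. So the terms containing $B$ combine to a derivative:
\[
 p\,\partial_t\Psi_t(u,v)=(H-\sL_2)\Psi_t(u,v)-\Psi_t(Z_pu,v)-\Psi_t(u,Z_{-p}v).
\]
Write $M_t=M(1/\cosh2t)$, which is continuous in $t$. Take the scalar product with $\Psi_t(u,v)$ and use Lemmas \ref{lm:vir}(2) and \ref{lm:boost}. For unit vectors $u,v\in F_{\le E}$ we obtain
\[
 \partial_t\|\Psi_t(u,v)\|^2\ge-4\Lambda M_t^2,
\]
with $\Lambda$ depending only on $\cc$. Integrating and taking suprema gives $M_t^2\le M_{t'}^2+4\Lambda\int_t^{t'}M_s^2\,ds$ for $t\le t'$. By Gronwall's inequality, $M_t\le\re^{2\Lambda(t'-t)}M_{t'}$. Finally, $\re^{2(t'-t)}\le2\cosh2t'/\cosh2t=2\delta/\delta'$.
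\end{proof}

\subsection{The crossed channel}

For $u,u'\in F$ define $\Phi(u',u)\in\overline F$ by
\[
 \<\Phi(u',u),a\>=\<u',Y(a,1)u\>\qquad(a\in F).
\]
By (F2) the right-hand side is $\<\re^Ku',Y(u,-1)a\>$. So \eqref{eq:adj} gives
\begin{equation}\label{eq:Phi}
 \Phi(u',u)=Y(\re^{-K}Ju,-1)\,\re^Ku'.
\end{equation}
By \eqref{eq:scale} and \eqref{eq:inH}, $\delta^H\Phi(u',u)\in\cH$ for $0<\delta<1$. Hence the following quantity is finite:
\[
 N(\delta)=\sup\big\{\|\delta^H\Phi(u',u)\| : u,u'\in F_{\le E},\ \|u\|=\|u'\|=1\big\}.
\]
Theorem \ref{th:energy} says that $N(1/E)$ is bounded independently of $E$.

\begin{lemma}\label{lm:crossing}
Let $0<x<1$ and $\epsilon=1-x^2$. For $u,u',v,v'\in F$,
\begin{equation}\label{eq:crossing}
 \<Y(R_xu',x)v',\,Y(R_xu,x)v\>=\big\<\Phi(x^{-H}v',x^Hv),\ \epsilon^H\Phi(Jx^{-H}u',Jx^Hu)\big\>,
\end{equation}
where the right-hand side is an absolutely convergent sum over homogeneous components. Consequently $M(\delta)\le\sqrt2N(\delta)$ and $N(\delta)\le\sqrt2M(\delta)$ for $\delta\le1/E$.
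\end{lemma}
\begin{proof}
Put $a=\epsilon^H\re^{-K}u$ and $b=\epsilon^H\re^KJu'$. By \eqref{eq:Phi} and \eqref{eq:scale}, $Y(a,-\epsilon)b=\epsilon^H\Phi(Ju',Ju)$. Property (F3) at $(\ze_1,\ze_2)=(x^2,1)$, followed by \eqref{eq:scale}, gives
\begin{align*}
 \<\Phi(v',v),\epsilon^H\Phi(Ju',Ju)\>&=\<v',Y(b,1)Y(a,x^2)v\>\\
 &=\<x^Hv',\,Y(x^{-H}b,1/x)\,Y(x^{-H}a,x)\,x^{-H}v\>.
\end{align*}
We have $x^{-H}a=R_xx^{-H}u$. Using $x+\epsilon/x=1/x$, we also have
\[
 \re^{xK}x^{-2H}J\,R_xx^Hu'=(\epsilon/x^2)^H\re^{K/x}x^HJu'=x^{-H}b .
\]
By \eqref{eq:adj}, the expression above therefore equals
\[
 \<Y(R_xx^Hu',x)x^Hv',\ Y(R_xx^{-H}u,x)x^{-H}v\>.
\]
Renaming the four vectors gives \eqref{eq:crossing}.

Now let $\epsilon=\delta^2$, and put one factor $\delta^H$ on each side of the pairing. On $F_{\le E}$ we have $\|x^H\|\le1$ and $\|x^{-H}\|\le x^{-E}$. Taking $u'=u$ and $v'=v$ gives $M^2\le x^{-2E}N^2$. Choosing instead $u,u'$ so that the two vectors $\Phi$ coincide gives $N^2\le x^{-2E}M^2$. For $\delta\le1/E$ we have $x^{2E}\ge1-E\delta^2\ge\frac12$.
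\end{proof}

\subsection{Proof of Theorem \ref{th:energy}}\label{sec:close}

Let $\delta=1/E$ and $N=N(\delta)$. All constants below are independent of $E$.

\paragraph{(a) Fields of low dimension.}
The space $F_{\le\Lambda+1}$ is finite-dimensional and does not depend on $E$. Hence $\|2^{-H}\Phi(w',w)\|\le C\|w'\|\|w\|$ for $w,w'$ in it.

Define $y\in(0,1)$ by $1-y^2=\delta/2$. Then $y^{2E}\ge\frac12$ and $y^2\ge\frac34$. Apply \eqref{eq:crossing} at the point $y$, and split $(\delta/2)^H=\delta^H2^{-H}$ between the two sides of the pairing. For $w\in F_{\le\Lambda+1}$ and $u\in F_{\le E}$ this gives
\begin{align*}
 \|Y(R_yw,y)u\|^2&\le\|\delta^H\Phi(y^{-H}u,y^Hu)\|\,\|2^{-H}\Phi(Jy^{-H}w,Jy^Hw)\|\\
 &\le CN\|u\|^2\|w\|^2 .
\end{align*}
Given $a\in F_{\le\Lambda+1}$, take $w=\re^{yK}(2y)^Ha$. Then $\|w\|\le C\|a\|$ and $R_yw=y^H\delta^Ha$. For unit vectors $u,u'\in F_{\le E}$, \eqref{eq:scale} yields
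\[
 |\<\delta^H\Phi(u',u),a\>|=|\<y^{-H}u',\,Y(R_yw,y)y^Hu\>|\le CN^{1/2}\|a\|.
\]
That is,
\begin{equation}\label{eq:light}
 \|\Pi_{\Lambda+1}\delta^H\Phi(u',u)\|\le CN^{1/2}.
\end{equation}

\paragraph{(b) Absorbing the remaining fields.}
Let $0<\lambda<1$. On the orthogonal complement of $F_{\le\Lambda+1}$, the operator $\lambda^H$ has norm at most $\lambda^{\Lambda+1}$. So \eqref{eq:light} implies $N(\lambda\delta)\le CN^{1/2}+\lambda^{\Lambda+1}N$. By Lemmas \ref{lm:doubling} and \ref{lm:crossing},
\[
 N\le2(2/\lambda)^\Lambda N(\lambda\delta)\le2(2/\lambda)^\Lambda CN^{1/2}+2^{\Lambda+1}\lambda N .
\]
Choose $\lambda=2^{-\Lambda-2}$, so that the last term is $N/2$. Since $N$ is finite, it follows that $N\le C$. The theorem follows from $\<u',Y(a,1)u\>=\<\delta^H\Phi(u',u),E^Ha\>$. \qed

\begin{corollary}\label{cor:PEB}
For every homogeneous vector $a$ of a unitary full VOA there is $C_a$ such that
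\begin{align}
 \|a(r,s)b\|&\le C_a(1+|r|+|s|)^{\Delta_a}\|(1+H)^{\Delta_a}b\|&&(b\in F,\ r,s\in\bbR),\label{eq:PEB}\\
 \|\re^{-\beta H}Y(a,1)\re^{-\beta H}\|&\le C_a\beta^{-\Delta_a}&&(0<\beta\le1).\label{eq:heat}
\end{align}
In particular, the polynomial energy bounds of \cite{AMT,CKLW} always hold.
\end{corollary}
\begin{proof}
For homogeneous $b$, the vector $a(r,s)b$ is a homogeneous component of $Y(a,1)b$. Apply Theorem \ref{th:energy} with $E=2+\Delta_a+\Delta_b+|r|+|s|$. Since $a(r,s)$ maps different weight spaces to orthogonal ones, \eqref{eq:PEB} follows for all $b$.

For \eqref{eq:heat}, write $\re^{-\beta H}=\int_0^\infty\beta\re^{-\beta E}\Pi_E\,dE$ on both sides and use $\|\Pi_EY(a,1)\Pi_{E'}\|\le C\|a\|(2+E+E')^{\Delta_a}$.
\end{proof}

\begin{remark}
The exponent in Theorem \ref{th:energy} is optimal for every quasi-primary $a\ne0$. Indeed, $Y(a,1)\vac=\re^Pa$, and $\|\Pi_{\Delta_a+k}\re^Pa\|^2=\binom{2\Delta_a+k}{k}\|a\|^2$ is of order $k^{2\Delta_a}$.
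\end{remark}

\section{Correlation functions}\label{sec:corr}

\begin{theorem}\label{th:corr}
Let $F$ be a simple unitary full VOA and let $a_1,\dots,a_n$ be homogeneous. There is a unique real analytic function $S_n^{\ba}$ on $X_n(\bbC)$ such that, for $|\ze_1|>\dots>|\ze_n|>0$,
\begin{equation}\label{eq:defS}
 S_n^{\ba}(\bz)=\lim_{E\to\infty}\<\vac,Y(a_1,\ze_1)\Pi_EY(a_2,\ze_2)\Pi_E\cdots\Pi_EY(a_n,\ze_n)\vac\>.
\end{equation}
It has the following properties.
\begin{enumerate}
\item It is invariant under translations and under simultaneous permutations of the $a_j$ and $\ze_j$.
\item If the $a_j$ are quasi-primary, then $S_n^{\ba}(\bz)=\prod_j\gamma'(\ze_j)^{\uh_j}\,S_n^{\ba}(\gamma\bz)$ for all $\gamma\in\mathrm{PSL}_2(\bbC)$ with $\gamma\ze_j\ne\infty$.
\item For $n\ge2$, with $d_j=\min_{k\ne j}|\ze_j-\ze_k|$ and $C_a$ as in \eqref{eq:heat},
\begin{equation}\label{eq:pointwise}
 |S_n^{\ba}(\bz)|\le\prod_{j=1}^nC_{a_j}\Big(\frac{2\re n}{d_j}\Big)^{\Delta_j}.
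\end{equation}
\end{enumerate}
\end{theorem}

If $F$ is locally $C_1$-cofinite, these are the functions used in \cite{AMT}. Indeed, \eqref{eq:defS} is then a limit of partial sums of the absolutely convergent series that defines them.

\subsection{Vertex operators as bounded operators}

For $\rho>0$ let $\cH_\rho\subset\overline F$ be the completion of $F$ in the norm $\|\rho^{-H}v\|$. These spaces increase with $\rho$, and $\cH_1=\cH$. By \eqref{eq:scale},
\[
 \rho'^{-H}Y(a,\ze)\rho^H=\ze^{-\uh_a}(\ze/\rho')^{\uL}\,Y(a,1)\,(\rho/\ze)^{\uL}.
\]
So for $\rho<|\ze|<\rho'$, \eqref{eq:heat} shows that $Y(a,\ze)$ is bounded from $\cH_\rho$ to $\cH_{\rho'}$, with
\begin{equation}\label{eq:annulus}
 \|Y(a,\ze)\|\le C_a(|\ze|\beta)^{-\Delta_a},\qquad\beta=\min\{1,\log(\rho'/|\ze|),\log(|\ze|/\rho)\}.
\end{equation}
It is real analytic in $\ze$ in operator norm, because $\re^{sL_0+s'\bar L_0}$ is holomorphic for $\Rea s,\Rea s'<0$.

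Call $\bz$ \textbf{generic} if the $|\ze_j|$ are distinct and nonzero. For generic $\bz$ let $W^{\ba}(\bz)$ be the product of the $Y(a_j,\ze_j)$, with larger moduli to the left. It is bounded from $\cH_\rho$ to $\cH_{\rho'}$ whenever $\rho<|\ze_j|<\rho'$ for all $j$. Since $\Pi_E\to1$ strongly on each $\cH_\rho$, the limit \eqref{eq:defS} exists and equals $\<\vac,W^{\ba}(\bz)\vac\>$.

For $\sigma<\sigma'$, Lemma \ref{lm:vir}(1) bounds the norms of $L_{-1},\bar L_{-1}:\cH_\sigma\to\cH_{\sigma'}$ by
\[
 \sup_{\Delta\ge0}\ \sigma'^{-1}(\Delta+1)(\sigma/\sigma')^\Delta\le2/(\sigma'-\sigma).
\]
Divide $[\sigma,\sigma']$ into $k$ equal parts. The $k$-th term of the exponential series of $\cT_w=\re^{wL_{-1}+\bar w\bar L_{-1}}$ then has norm at most $(4\re|w|/(\sigma'-\sigma))^k$. Thus $\cT_w:\cH_\sigma\to\cH_{\sigma'}$ is bounded and real analytic for $|w|<(\sigma'-\sigma)/12$. By (F1) and density,
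\begin{equation}\label{eq:transl}
 \sum_j\partial_{\ze_j}W^{\ba}(\bz)=[L_{-1},W^{\ba}(\bz)],\qquad\sum_j\partial_{\bar\ze_j}W^{\ba}(\bz)=[\bar L_{-1},W^{\ba}(\bz)].
\end{equation}

\begin{lemma}\label{lm:two}
For $\rho<\rho'$, the function $W^{(a,b)}(\ze_1,\ze_2):\cH_\rho\to\cH_{\rho'}$ extends real analytically to all pairs of distinct points of the annulus $\rho<|\ze|<\rho'$.
\end{lemma}
\begin{proof}
For $u,v\in F$ let $\mu_{u,v}$ be the function of (F3). It equals $\<u,W^{(a,b)}v\>$ at generic points. Take $\ze_1\ne\ze_2$ of equal modulus, and choose $\rho<\sigma<|\ze_1|<\sigma'<\rho'$. Put $w_0=\min\{\sigma-\rho,\rho'-\sigma'\}/12$.

Let $\bo$ be generic with $\sigma<|\omega_j|<\sigma'$. We claim that
\[
 \mu_{u,v}(\omega_1+w,\omega_2+w)=\<u,\cT_wW^{(a,b)}(\bo)\cT_{-w}v\>\qquad(|w|<w_0).
\]
Both sides are real analytic on this disc, and by \eqref{eq:transl} they have the same Taylor series at $w=0$. This proves the claim.

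Now fix a small $w$ with $|\ze_1-w|\ne|\ze_2-w|$. Near $\bz$, the operator $\cT_wW^{(a,b)}(\bz'-w)\cT_{-w}$ is bounded and real analytic in $\bz'$, and its matrix elements are $\mu_{u,v}(\bz')$. It is the required extension.
\end{proof}

\subsection{Proof of Theorem \ref{th:corr}}

\paragraph{(a) Existence and symmetry.}
Let $X_n'\subset X_n(\bbC)$ be the open set where no $\ze_j$ vanishes and no three have the same modulus. Given $\bz\in X_n'$, enclose the points of each modulus in an annulus, the annuli being disjoint. Each annulus contains one or two points. Multiply the corresponding operators in radial order, using Lemma \ref{lm:two} for the pairs. The same annuli serve for nearby points.

In this way $\<\vac,W^{\ba}(\bz)\vac\>$ extends to a real analytic function $\tilde S$ on $X_n'$. It is symmetric by construction. By \eqref{eq:transl} it is annihilated by $\sum_j\partial_{\ze_j}$ and $\sum_j\partial_{\bar\ze_j}$ at generic points, and hence on all of $X_n'$.

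Fix $\bz\in X_n(\bbC)$. At most one point is equidistant from three distinct points. So the set of $w$ with $\bz+w\in X_n'$ has finite complement in $\bbC$, and is therefore connected. Thus $\tilde S(\bz+w)$ does not depend on $w$, and we call it $S_n^{\ba}(\bz)$. One $w$ serves for a whole neighbourhood of $\bz$, so $S_n^{\ba}$ is real analytic. Property (1) is clear. Uniqueness holds because $X_n(\bbC)$ is connected.

\paragraph{(b) Global conformal invariance.}
Property (2) holds for translations by (1), and for $\ze\mapsto\omega\ze$ by \eqref{eq:scale}. For $\gamma\ze=1/\ze$ we have $\gamma'(\ze)=-\ze^{-2}$. In this case apply \eqref{eq:bil} to each factor in \eqref{eq:defS}, and use the symmetry of the bilinear form and (1). These maps generate $\mathrm{PSL}_2(\bbC)$. By the chain rule, (2) holds for any $\gamma$ on a dense set of $\bz$, and then by continuity.

\paragraph{(c) The pointwise bound.}
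As in \cite[Lemma II.11]{Simon} and \cite{AMT}, we look for a direction that separates the points. For $|e|=1$ put $\kappa_j(e)=\min_{k\ne j}|\Rea\bar e(\ze_j-\ze_k)|$, and suppose that all of these are positive. As $r\to\infty$,
\[
 |\ze_j+re|=r+\Rea(\bar e\ze_j)+O(1/r).
\]
Apply \eqref{eq:annulus} to each factor of $W^{\ba}(\bz+re)$. As intermediate radii take the geometric means of consecutive moduli. The extreme radii are free, since $\vac$ has norm $1$ in every $\cH_\rho$. The $j$-th factor then has $\beta\ge(\kappa_j+o(1))/(2r)$. By translation invariance, letting $r\to\infty$ gives
\[
 |S_n^{\ba}(\bz)|\le\prod_jC_{a_j}(2/\kappa_j(e))^{\Delta_j}.
\]
Let $e$ be uniformly distributed on the circle. For $0<t<1$, the probability that $\kappa_j(e)<td_j$ is at most $(n-1)\frac2\pi\arcsin t\le nt$. So the mean of $\log(d_j/\kappa_j)$ is at most $\int_0^\infty\min\{1,n\re^{-s}\}\,ds=1+\log n$. Hence some $e$ satisfies $\sum_j\Delta_j\log(d_j/\kappa_j)\le\sum_j\Delta_j\log(\re n)$, which gives \eqref{eq:pointwise}. \qed

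\section{Proof of the OS axioms}\label{sec:OS}

\begin{theorem}\label{th:OS}
Let $F$ be a simple unitary full VOA and $\Upsilon$ a finite set of Hermite quasi-primary vectors. For $\ba\in\Upsilon^n$ and $f\in\scS_{\ne}(\bbR^{2n})$, the integral
\[
 S_n^{\ba}(f)=\int S_n^{\ba}(\bz)f(\bz)\,d\tau_1d\xi_1\cdots d\tau_nd\xi_n
\]
converges absolutely. These functionals satisfy (OS0$\,'$), (OS1)--(OS4), (OSC) and (E0$\,''$).
\end{theorem}

Once absolute convergence is known, (OS1), (OS3) and (OSC) follow from Theorem \ref{th:corr}(1),(2) by a change of variables. We treat the other conditions in turn.

\subsection{Linear growth and extension to coinciding points}\label{sec:LG}

Fix an integer $k\ge1$ with $k\ge\Delta_a$ for all $a\in\Upsilon$, and let $s=2k+2$. We use the norm
\[
 \|f\|_s=\sup_{\bz}\ \max_{|\alpha_1|,\dots,|\alpha_n|\le s}\ \prod_j(1+|\ze_j|^2)^{s/2}\cdot|\partial_1^{\alpha_1}\cdots\partial_n^{\alpha_n}f(\bz)|,
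\]
where $\partial_j$ acts on $\ze_j\in\bbR^2$. It satisfies $\|f\|_s\le|f|_{sn}$ and $\|f_1\otimes\dots\otimes f_n\|_s=\prod_j|f_j|_s$. We show that
\begin{equation}\label{eq:LG}
 \int|S_n^{\ba}f|\le C^nn^{kn}\|f\|_s\qquad(f\in\scS_{\ne}(\bbR^{2n})),
\end{equation}
with $C$ depending only on $\Upsilon$. As $S_1^a$ is constant, we may assume $n\ge2$.

Given $\bz$, take a spanning tree of minimal total length on $\{\ze_1,\dots,\ze_n\}$. Each vertex $\ze_j$ meets an edge of length $d_j$. Otherwise we could add such an edge and remove the other edge at $\ze_j$ in the resulting cycle, shortening the tree. Write $|l|$ for the length of an edge $l$. Each edge has two ends, so
\begin{equation}\label{eq:tree}
 \prod_j\min\{1,d_j\}\ge\prod_{l}\min\{1,|l|\}^2 .
\end{equation}

Choose a root and go through the other vertices, each before its parent. If the edge $l$ from $\ze_j$ to its parent has $|l|\le1$, apply Taylor's formula of order $2k$ in the $j$-th variable, centred at the parent. The parent has not yet been moved, and all derivatives of $f$ vanish at coinciding points. So only the remainder survives. Since $2^k/(2k)!\le1$, the current value is at most $|l|^{2k}$ times the value of a further derivative $\partial_j^{\alpha_j}$, $|\alpha_j|=2k$, with $\ze_j$ moved to some point of $l$.

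At the end, each variable has been differentiated at most $2k$ times and moved by at most $1$. Therefore
\[
 |f(\bz)|\le3^{sn/2}\|f\|_s\prod_l\min\{1,|l|\}^{2k}\prod_j(1+|\ze_j|^2)^{-s/2}.
\]
Together with \eqref{eq:pointwise} and \eqref{eq:tree}, this proves \eqref{eq:LG}, because $s>2$.

Since $n^n\le\re^nn!$ and $C^n\le\re^Cn!$, we obtain (OS0$'$). By the Hahn-Banach theorem, $S_n^{\ba}$ extends to $\scS(\bbR^{2n})$ with the same bound in terms of $\|\cdot\|_s$. This gives (E0$''$).

\subsection{Reflection positivity}

As in \cite{AMT}, we pass to the unit disc. The map $\gamma\omega=(1-\omega)/(1+\omega)$ sends the right half-plane onto the disc, and
\begin{equation}\label{eq:cayley}
 \gamma(\theta\omega)=1/\overline{\gamma\omega},\qquad\gamma'(\theta\omega)=\overline{\gamma'(\omega)}\cdot\overline{\gamma\omega}^{\,-2}.
\end{equation}
Let $G_n$ be the set of $\bo$ with $\Rea\omega_j>0$ and $\gamma\bo$ generic. It is open and has full measure in the product of half-planes. On $G_n$ define the continuous $\cH$-valued function
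\[
 \Xi^{\ba}(\bo)=\prod_j\gamma'(\omega_j)^{\uh_j}\,W^{\ba}(\gamma\bo)\vac,
\]
and put $\Xi=\vac$ for $n=0$.

For Hermite quasi-primary $b$, \eqref{eq:adj} reads $\<Y(b,\ze)v,u\>=\bar\ze^{-2\uh_b}\<v,Y(b,1/\bar\ze)u\>$. Apply this to the truncated products and let $E\to\infty$. With \eqref{eq:cayley} and Theorem \ref{th:corr}(2), we get
\[
 \<\Xi^{\bb}(\bo'),\Xi^{\ba}(\bo)\>=S^{(\bb,\ba)}(\theta\bo',\bo).
\]
By symmetry and a change of variables, the sum in (OS2) equals
\[
 \sum_{\ba,\bb}\iint\overline{f^{\bb}(\bo')}\,f^{\ba}(\bo)\,S^{(\bb,\ba)}(\theta\bo',\bo).
\]
These integrals converge absolutely by \eqref{eq:LG}. If we restrict them to compact subsets of the $G_n$, the sum becomes $\|\sum_{\ba}\int f^{\ba}\,\Xi^{\ba}\|^2\ge0$. Exhausting the $G_n$ by compact sets proves (OS2).

\subsection{Clustering}

We first show that, for generic $\bz\in X_m(\bbC)$ and $\bz'\in X_n(\bbC)$,
\begin{equation}\label{eq:cluster}
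 \lim_{|w|\to\infty}S_{m+n}^{(\ba,\bb)}(\bz,\bz'+w)=S_m^{\ba}(\bz)\,S_n^{\bb}(\bz').
\end{equation}
Let $\gamma z=wz/(w-z)$. Then $\gamma\ze_j\to\ze_j$ and $\gamma'(\ze_j)\to1$. Moreover, $\gamma'(\ze_k'+w)=w^2\ze_k'^{-2}$ and $\gamma(\ze_k'+w)=w^2\eta_k$, where $\eta_k\to-1/\ze_k'$. By Theorem \ref{th:corr}(2) and \eqref{eq:scale}, for large $|w|$,
\[
 S_{m+n}^{(\ba,\bb)}(\bz,\bz'+w)=\prod_j\gamma'(\ze_j)^{\uh_{a_j}}\prod_k(\ze_k'^{-2})^{\uh_{b_k}}\ \big\<\vac,W^{\bb}(\pmb\eta)\,(w^2)^{-\uL}\,W^{\ba}(\gamma\bz)\vac\big\>.
\]
The nonzero spectrum of $H$ is bounded away from $0$, and $F_{0,0}=\bbC\vac$. So for any $\rho,\rho'$, the operator $(w^2)^{-\uL}:\cH_\rho\to\cH_{\rho'}$ tends in norm to the projection onto $\vac$. The limit is therefore
\[
 S_m^{\ba}(\bz)\prod_k(\ze_k'^{-2})^{\uh_{b_k}}\,S_n^{\bb}(-1/\ze_1',\dots,-1/\ze_n').
\]
Covariance under $z\mapsto-1/z$ turns this into \eqref{eq:cluster}.

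Now let $f,g\in\scS_+$ and $w\in\ri\bbR$. Let $\kappa$ be the minimum of $1$ and the differences $|\tau_j-\tau_k|$, $j\neq k$, between the real parts of the $m+n$ points. It does not depend on $w$. By \eqref{eq:pointwise}, $|S_{m+n}(\bz,\bz'+w)|\le C\kappa^{-p}$ with $C$ and $p$ independent of $w$. The function $\Theta f^*\otimes g$ vanishes to infinite order where $\kappa=0$, so $\kappa^{-p}|\Theta f^*\otimes g|$ is integrable. Generic points have full measure, and (OS4) follows from \eqref{eq:cluster} by dominated convergence. This completes the proof of Theorem \ref{th:OS}. \qed

\section{Examples: the chiral case}\label{sec:chiral}

Theorem \ref{th:OS} leaves only simplicity and unitarity to be checked in examples. In particular it applies to every simple unitary VOA $V$, regarded as a full VOA with $F_{h,0}=V_h$ and $\bar\nu=0$. In this case the optimal exponent has a further consequence.

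Let $S^1=\bbR/2\pi\bbZ$. For $a\in V_d$ write $Y(a,z)=\sum a_nz^{-n-d}$. By Corollary \ref{cor:PEB}, $V$ is energy-bounded. So for $f\in C^\infty(S^1)$ the closure $Y(a,f)$ of $\sum\hat f_na_n$ is defined. For an open interval $I$, let $\cA_V(I)$ be the von Neumann algebra generated by all $Y(a,f)$ with $\supp f\subset I$. The VOA is \textbf{strongly local} if $\cA_V(I)\subset\cA_V(I')'$, where $I'$ is the interior of the complement of $I$.

\begin{theorem}\label{th:local}
Every simple unitary VOA is strongly local.
\end{theorem}

Let $\scF$ consist of $\nu$ and all homogeneous Virasoro primary vectors. This set generates $V$ and is stable under $J$. Let $\cH^\infty=\bigcap_kD(L_0^k)$, with its Fr\'echet topology. We use the following facts about energy-bounded simple unitary VOAs, from \cite[Sections 3.2 and 6, Theorem 8.1]{CKLW}. For the transformation law of $\nu$ see also \cite{FH}.
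\begin{itemize}
\item[(C1)] $\cH^\infty$ is a common invariant core for the $Y(a,f)$. They act continuously on it, and commute on it when the supports are disjoint. For $a\in\scF$ we have $Y(a,f)^*\supset Y(Ja,\bar f)$.
\item[(C2)] There is a projective unitary representation $U$ of $\mathrm{Diff}_+(S^1)$ which preserves $\cH^\infty$. For real $g$, the operator $T(g)=Y(\nu,g)$ is self-adjoint. The group $\re^{\ri tT(g)}$ represents the flow of $g\partial_x$ and is continuous on $\cH^\infty$. For $a\in\scF$ of weight $d$,
\[
 U(\gamma)Y(a,f)U(\gamma)^*=Y\big(a,(\gamma'^{\,d-1}f)\circ\gamma^{-1}\big)+\sigma_a(\gamma,f).
\]
Here $\sigma_a=0$ for primary $a$. With $\{\gamma,x\}$ the Schwarzian derivative,
\[
 \sigma_\nu(\gamma,f)=-\frac c{24\pi}\int f\Big(\{\gamma,x\}+\tfrac12(\gamma'^2-1)\Big)dx .
\]
\item[(C3)] Let $\cA_{\scF}(I)$ be generated by the $Y(a,f)$ with $a\in\scF$ and $\supp f\subset I$. If $\cA_{\scF}(I)$ commutes with $\cA_{\scF}(I')$, then $V$ is strongly local.
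\end{itemize}

\begin{proof}[Proof of Theorem \ref{th:local}]
Fix $a\in\scF$ of weight $d$ and $f$ with $\supp f\subset I$. Choose a smooth $\chi$ with $0\le\chi\le1$, supported in $I$ and equal to $1$ near $\supp f$. For $0\le\epsilon\le1$ put
\[
 A_\epsilon=T(\chi^2+\epsilon)+1+\frac c{12\pi}\int\chi'^2dx .
\]

\emph{(a) A local energy bound.} We show that, with $k=d+1$,
\begin{equation}\label{eq:localbound}
 \|Y(a,f)\psi\|\le C\|A_0^{2k}\psi\|\qquad(\psi\in\cH^\infty).
\end{equation}
Let $\epsilon>0$, $g=\chi^2+\epsilon$ and $\ell=\frac1{2\pi}\int dx/g\ge\frac12$. Let $\gamma$ be a diffeomorphism with $\gamma'=1/(\ell g)$. By (C2) and an integration by parts,
\[
 U(\gamma)T(g)U(\gamma)^*=\ell^{-1}L_0+\frac c{24}(\hat g_0-\ell^{-1})-\frac c{48\pi}\int\frac{g'^2}g\,dx .
\]
We have $\hat g_0\ell\ge1$ by the Cauchy-Schwarz inequality, and $g'^2/g\le4\chi'^2$. Hence $U(\gamma)A_\epsilon U(\gamma)^*=\ell^{-1}L_0+m$ with $m\ge1$. So the spectral projection $Q_E$ of $A_\epsilon$ for $[1,E]$ satisfies $U(\gamma)Q_EU(\gamma)^*\le\Pi_{\ell E}$.

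Let $f_1$ be smooth with $\supp f_1\subset\supp f$. Near $\supp f$, the derivative $\gamma'$ is constant and at most $1/\ell\le2$. Therefore $\tilde f_1=(\gamma'^{\,d-1}f_1)\circ\gamma^{-1}$ satisfies $\|\tilde f_1\|_{L^1}\le\ell^{-d}\|f_1\|_{L^1}$, and $|\sigma_a(\gamma,f_1)|\le C\|f_1\|_{L^1}$. As a form on $V$,
\[
 Y(a,\tilde f_1)=\frac1{2\pi}\int\tilde f_1(x)\,\re^{\ri xL_0}Y(a,1)\re^{-\ri xL_0}dx,
\]
where $Y(a,1)$ is the pointlike field. Theorem \ref{th:energy}, applied at the energy $4\ell E\ge2$, gives
\[
 \|Q_EY(a,f_1)Q_E\|\le C\big((4\ell E)^d\ell^{-d}+1\big)\|f_1\|_{L^1}\le CE^d\|f_1\|_{L^1}\qquad(E\ge1).
\]
The powers of $\ell$ cancel, so $C$ is independent of $\epsilon$. This is where the optimal exponent is needed. Writing $A_\epsilon^{-k}=\int_1^\infty kE^{-k-1}Q_E\,dE$, we obtain
\[
 |\<\psi',Y(a,f_1)\psi\>|\le C\|f_1\|_{L^1}\|A_\epsilon^k\psi'\|\,\|A_\epsilon^k\psi\|\qquad(\psi,\psi'\in\cH^\infty).
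\]

By (C1), $T(\chi^2-1)$ commutes with $Y(a,f_1)$ on $\cH^\infty$. Hence $[A_\epsilon,Y(a,f_1)]=\ri(1+\epsilon)Y(a,f_1')$, and
\[
 A_\epsilon^kY(a,f)=\sum_{j=0}^k\binom kj\big(\ri(1+\epsilon)\big)^jY(a,f^{(j)})A_\epsilon^{k-j}.
\]
Since $A_\epsilon\ge1$, it follows that $|\<A_\epsilon^k\psi',Y(a,f)\psi\>|\le C\|A_\epsilon^k\psi'\|\|A_\epsilon^{2k}\psi\|$. As $A_\epsilon^k\cH^\infty=\cH^\infty$, this means $\|Y(a,f)\psi\|\le C\|A_\epsilon^{2k}\psi\|$. On $\cH^\infty$ we have $A_\epsilon=A_0+\epsilon L_0$, so letting $\epsilon\to0$ gives \eqref{eq:localbound}.

\emph{(b) Commutation of the algebras.} Let $\rho_n\in C_c^\infty(\bbR)$ be an approximate identity and put $\eta_n=\int\rho_n(t)\re^{\ri tA_0}dt$. By (C2), $\eta_n$ and $\eta_n^*$ preserve $\cH^\infty$, and $\eta_n\to1$ strongly on $\cH$ and on $\cH^\infty$. The operator $A_0^{2k}\eta_n$ is bounded. By \eqref{eq:localbound} and closedness, $Y(a,f)\eta_n$ is therefore an everywhere defined bounded operator $D_n$. On $\cH^\infty$ its adjoint is $\eta_n^*Y(Ja,\bar f)$.

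Let $b\in\scF$ and $\supp f_2\subset I'$. The flow of $\chi^2\partial_x$ is the identity on $I'$. By (C1) and (C2), $D_n$ and $D_n^*$ preserve the core $\cH^\infty$ of $Y(b,f_2)$ and commute with $Y(b,f_2)$ on it. Hence $D_n\in\cA_{\scF}(I')'$.

For $Z\in\cA_{\scF}(I')$ and $\psi\in\cH^\infty$ we now have $\eta_nZ\psi\to Z\psi$ and
\[
 Y(a,f)\eta_nZ\psi=D_nZ\psi=ZD_n\psi\longrightarrow ZY(a,f)\psi .
\]
Thus $ZY(a,f)\subset Y(a,f)Z$, and the same holds for $Z^*$. So $\cA_{\scF}(I)\subset\cA_{\scF}(I')'$, and (C3) applies.
\end{proof}

Conformal nets correspond bijectively to strongly local simple unitary VOAs, by \cite{CKLW,HT25,HT26a,HT26b}. By Theorem \ref{th:local}, they therefore correspond bijectively to all simple unitary VOAs.

\section{Outlook}\label{sec:outlook}

Several questions are not settled here. We have not constructed a two-dimensional net of von Neumann algebras from a general unitary full VOA. The argument of Section \ref{sec:chiral} suggests a way to do so. The correlation functions were obtained as products of bounded operators, and we do not claim that the associated multiple series converge absolutely when $F$ is not locally $C_1$-cofinite.

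The exponents of the $d_j$ in \eqref{eq:pointwise} are optimal, as the two-point functions show, but we do not know whether the factor $n$ is necessary. Finally, the extension to coinciding points in (E0$''$) is not canonical. It remains open when it can be chosen to consist of the moments of a measure.

\end{document}
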